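# Finite-sample validity of the Behrens–Fisher solution in factorial designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Behrens–Fisher interval is the oldest method for comparing normal means with unknown and unequal variances. Its reference distribution arises by studentizing a resample in each group and rescaling it with the observed standard errors, a device that Ditzhaus and Smaga (2023) justified asymptotically for multiple contrast tests. Two finite-sample questions have remained open. (1) Does the interval always cover with at least the nominal probability, as Robinson (1976) concluded from numerical work? (2) Does the same hold for simultaneous intervals? We answer the first question affirmatively for every level, number of groups, contrast and choice of sample sizes. The result allows arbitrary known laws of the scale estimators and an additional symmetric log-concave error. The proof also yields a valid interval that is strictly shorter for every data set, and a valid interval that matches Welch's through its first correction term. The second question has a negative answer in every balanced design with at least three groups of at least three observations. We give two simultaneous procedures that do keep the level.

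## 1 Introduction

Consider two independent normal samples with means $\bar X_i$, estimated standard errors $s_i$ and $\nu_i$ degrees of freedom. The interval of Behrens (1929) and Fisher (1935) for the difference of the expectations is

$$\bar X_1-\bar X_2\pm q(s_1,s_2),\qquad \Pr{}^*\big(|s_1T_1^*+s_2T_2^*|\le q(s_1,s_2)\big)=1-\alpha. \tag{1}$$

Here $T_1^*,T_2^*$ are independent Student variables with $\nu_1,\nu_2$ degrees of freedom, and the data are held fixed. The same interval is the credible interval of Jeffreys (1940) and inverts the generalized $p$-value of Tsui and Weerahandi (1989). Its extension to several inputs underlies the Monte Carlo evaluation of measurement uncertainty (JCGM, 2008).

The coverage probability of (1) depends on the variance ratio (Bartlett, 1936), and no sufficiently regular procedure based on the sufficient statistics has constant coverage (Linnik, 1968). The relevant question is therefore whether the coverage can fall below $1-\alpha$. Robinson (1976) reported, on the basis of computations, that it does not. We call this statement *Robinson's conjecture*. Tang and Tsui (2007) derived a closed-form bound from which they concluded that it holds approximately, and Hannig et al. (2006) proved asymptotic correctness. To the best of our knowledge, no proof for all finite samples is available.

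Guarantees are known for other intervals. These include the pairing method of Scheffé (1943), the use of the smaller number of degrees of freedom (Hsu, 1938; Mickey and Brown, 1966), and the weighted critical value of Banerjee (1961). The popular approximation of Welch (1947) has no such guarantee.

Our starting point is a resampling device of Ditzhaus and Smaga (2023). For multiple contrast tests on coefficients of variation, they multiply a pooled bootstrap deviation by $\widehat{\boldsymbol\Sigma}^{1/2}(\widehat{\boldsymbol\Sigma}^b)^{-1/2}$. The second factor removes the resampled scale, and the first installs the observed one. For group means and a normal resampling population, the $i$th entry becomes $s_iT_i^*$, so that (1) is recovered. In this form, the variance of each group is multiplied by the ratio of an observed to a resampled scale error. We carry out the same operation once for the whole contrast, using a weighted geometric mean of the scale errors. The resulting interval is not computable, but it is exact and always lies inside (1).

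The convexity behind this step has a known counterpart in location models, where the curvature of a hypothesis determines the direction in which its confidence or fiducial probability errs (Efron and Tibshirani, 1998; Martin, 2024).

Section 2 introduces the model and proves Robinson's conjecture in a general form. Section 3 applies it to factorial designs and constructs shorter valid intervals. Section 4 treats simultaneous inference, and Section 5 discusses what remains open. The proofs are collected in the appendix.

## 2 The framework

We observe an estimator $\widehat\theta$ of $\theta\in\mathbb R$ and scale estimators $\mathbf s=(s_1,\dots,s_k)$. Throughout, $\alpha\in(0,1)$.

**Assumption 1.** There are unknown $\sigma_1,\dots,\sigma_k>0$ such that

$$\widehat\theta=\theta+\sigma Z+N,\qquad \sigma^2=\sum_{i=1}^k\sigma_i^2,\qquad s_i^2=\sigma_i^2W_i,$$

where $Z$, $N$ and $\mathbf W=(W_1,\dots,W_k)$ are independent, and

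(a) $Z$ is standard normal;

(b) $\mathbf W$ has an arbitrary known distribution on $(0,\infty)^k$;

(c) $N=0$, or $N$ has a known symmetric log-concave density.

The coordinates of $\mathbf W$ may be dependent. We write $\lambda_i=\sigma_i^2/\sigma^2$, $s^2=\sum_i s_i^2$ and $\widehat\lambda_i=s_i^2/s^2$.

Let $\mathbf W^*$ and $N^*$ be copies of $\mathbf W$ and $N$, and let $Z^*,Z_1^*,\dots,Z_k^*$ be standard normal. All of them are independent of each other and of the data, and $\Pr^*$ denotes probability given the data. Studentizing and rescaling gives

$$D^*=\sum_{i=1}^k s_i\frac{Z_i^*}{\sqrt{W_i^*}}+N^*. \tag{2}$$

Let $q(\mathbf s)$ be the $(1-\alpha)$-quantile of $|D^*|$ under $\Pr^*$. This distribution function is continuous and strictly increasing on $(0,\infty)$.

**Theorem 1 (Robinson's conjecture).** *Let Assumption 1 hold.*

*(a) For all $\theta,\sigma_1,\dots,\sigma_k$,*

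$$\Pr\big(|\widehat\theta-\theta|\le q(\mathbf s)\big)\ge1-\alpha .$$

*(b) The inequality is strict if $k\ge2$ and $W_1/W_2$ has no atoms.*

*(c) If $N=0$, the infimum of the coverage probability over $\sigma_1,\dots,\sigma_k$ equals $1-\alpha$.*

For $N=0$, part (a) has a short proof. Given the data and $\mathbf W^*$, the variable $D^*$ is centered normal with variance

$$\sigma^2\sum_{i=1}^k\lambda_i\frac{W_i}{W_i^*}\ \ge\ \sigma^2\,\frac{\prod_iW_i^{\lambda_i}}{\prod_i(W_i^*)^{\lambda_i}}, \tag{3}$$

by the inequality between the arithmetic and geometric means. Hence the $p$-value at the true $\theta$ satisfies

$$\Pr{}^*\big(|D^*|\ge|\widehat\theta-\theta|\big)\ \ge\ \Pr{}^*\left(\frac{(Z^*)^2}{\prod_i(W_i^*)^{\lambda_i}}\ge\frac{Z^2}{\prod_iW_i^{\lambda_i}}\right).$$

The two fractions are independent and have the same continuous distribution. The right-hand side is therefore uniform on $(0,1)$, which proves (a).

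When $N\neq0$, the error is no longer a multiple of a variable with a fixed law. The following lemma supplies a substitute for the logarithmic scale.

**Lemma 1.** *Under Assumption 1, $\Pr(|aZ+N|\le x)$ is strictly decreasing in $a>0$ for each $x>0$. Moreover, for every $\sigma>0$ there is a continuously differentiable bijection $\Lambda:(0,\infty)\to\mathbb R$ with $\Lambda'>0$ such that, for all $\delta,c\in\mathbb R$,*

$$\Pr\big(\Lambda(|\sigma e^\delta Z+N|)\le c\big)\le\Pr\big(\Lambda(|\sigma Z+N|)+\delta\le c\big).$$

Given $\mathbf s$, the error $\widehat\theta-\theta$ is symmetric, so each endpoint of the interval is a valid one-sided bound at level $1-\alpha/2$.

Validity also survives Monte Carlo approximation. Among $B$ draws of $|D^*|$, the number that exceed $|\widehat\theta-\theta|$ is binomial with the $p$-value as success probability. By Theorem 1, this number is stochastically at least uniform on $\{0,\dots,B\}$.

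## 3 Single contrasts in factorial designs

### 3.1 Designs and hypotheses

Let $X_{ij}\sim N(\mu_i,n_i\tau_i^2)$, $i=1,\dots,k$, $j=1,\dots,n_i$, be independent, with $\nu_i=n_i-1\ge1$. Thus $\tau_i$ is the standard error of $\bar X_i$. Its usual estimator satisfies $\widehat\tau_i^2=\tau_i^2W_i$, where the $W_i\sim\chi^2_{\nu_i}/\nu_i$ are independent of each other and of the means. We call this the *normal model*.

For $\theta=\mathbf h^\top\boldsymbol\mu$, we discard the groups with $h_i=0$. Assumption 1 then holds with

$$\widehat\theta=\mathbf h^\top\bar{\mathbf X},\qquad\sigma_i=|h_i|\tau_i,\qquad s_i=|h_i|\widehat\tau_i,\qquad N=0 .$$

The choice $\mathbf h=(1,-1)^\top$ gives (1). If the groups are the cells of a $2\times2$ layout, $\mathbf h=(1,1,-1,-1)^\top$ gives a main effect and $\mathbf h=(1,-1,-1,1)^\top$ the interaction. Contrasts in higher-way layouts are covered in the same manner.

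Assumption 1 also includes the following settings.

- **Other scale estimators.** Any positive, shift-invariant and scale-equivariant estimator, such as the range, may be used in each group. Only the law of $\mathbf W$ changes.
- **Regression.** Each group may follow its own normal linear model, with $\theta$ a linear combination of the coefficients.
- **Measurement uncertainty.** In a linear measurement model, JCGM (2008) propagates rescaled Student distributions for replicated inputs together with assigned distributions for the other inputs. If the latter are rectangular, triangular, symmetric trapezoidal or normal, their centered sum is symmetric and log-concave. The symmetric interval then has at least nominal coverage, provided these errors follow their assigned distributions.

### 3.2 Shorter valid intervals

By Theorem 1(b), the Behrens–Fisher interval is wider than necessary. To shorten it, we maximize exact but infeasible half-widths over the unknown weights. For $\boldsymbol\lambda$ in the probability simplex $\mathcal S$, define

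$$G_r(\boldsymbol\lambda,\mathbf W)=\Big(\sum_i\lambda_iW_i^r\Big)^{1/r}\quad(r\ne0),\qquad G_0(\boldsymbol\lambda,\mathbf W)=\prod_iW_i^{\lambda_i}.$$

Let $\kappa_r(\boldsymbol\lambda)$ be the $(1-\alpha)$-quantile of $Z^2/G_r(\boldsymbol\lambda,\mathbf W)$. For $r\in[0,1)$, let $K_r$ be the Rényi divergence of order $1-r$:

$$K_r(\boldsymbol\lambda,\widehat{\boldsymbol\lambda})=-\frac1r\log\sum_i\lambda_i^{1-r}\widehat\lambda_i^{\,r},\qquad K_0(\boldsymbol\lambda,\widehat{\boldsymbol\lambda})=\sum_i\lambda_i\log\frac{\lambda_i}{\widehat\lambda_i}.$$

The new half-width is given by

$$q_r(\mathbf s)^2=s^2\max_{\boldsymbol\lambda\in\mathcal S}\ \kappa_r(\boldsymbol\lambda)\exp\{-K_r(\boldsymbol\lambda,\widehat{\boldsymbol\lambda})\}. \tag{4}$$

For two groups, this is a one-dimensional maximization.

As a benchmark we use Welch's half-width $q_W=s\,t_{\widehat\nu,1-\alpha/2}$, where $\widehat\nu^{-1}=\sum_i\widehat\lambda_i^2/\nu_i$. We write $\nu=\min_i\nu_i$, $z=z_{1-\alpha/2}$ and $\Delta=\sum_i\widehat\lambda_i(1-\widehat\lambda_i)/\nu_i$.

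**Theorem 2.** *Consider the normal model with $k\ge2$ groups entering the contrast.*

*(a) For every $r\in[0,1)$, the interval $\widehat\theta\pm q_r(\mathbf s)$ has coverage probability at least $1-\alpha$.*

*(b) We have $q_0(\mathbf s)<q(\mathbf s)$ for all $\mathbf s\in(0,\infty)^k$.*

*(c) For fixed $k$ and $\alpha$, as $\nu\to\infty$, uniformly in $\mathbf s$ and $r\in[0,1)$,*

$$\log\frac{q^2}{q_W^2}=2\Delta+O(\nu^{-3/2}),\qquad\log\frac{q_r^2}{q_W^2}=(1-r)\Delta+O\Big(\nu^{-3/2}+\frac{1}{(1-r)\nu^2}\Big).$$

Parts (a) and (b) show that the Behrens–Fisher interval is inadmissible among valid intervals when length is the criterion.

For Banerjee's half-width $(\sum_it_{\nu_i,1-\alpha/2}^2s_i^2)^{1/2}$, the usual expansion of Student quantiles gives the coefficient $(z^2+1)/2$ in front of $\Delta$. At $\alpha=0.05$ this is $2.42$, compared with $2$ for $q$ and $1$ for $q_0$. The choice $r=1-\nu^{-1/2}$ removes the term altogether. It yields an interval that is valid at all sample sizes and satisfies $q_r=q_W\{1+O(\nu^{-3/2})\}$.

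## 4 Multiple testing

### 4.1 The rescaled max-type procedure

In the normal model, let $\mathbf h_1,\dots,\mathbf h_L$ be nonzero contrast vectors, and put

$$M=\max_{\ell}\frac{|\mathbf h_\ell^\top(\bar{\mathbf X}-\boldsymbol\mu)|}{(\sum_ih_{\ell i}^2\widehat\tau_i^2)^{1/2}},\qquad M^*=\max_\ell\frac{|\sum_ih_{\ell i}\widehat\tau_iT_i^*|}{(\sum_ih_{\ell i}^2\widehat\tau_i^2)^{1/2}},$$

with independent $T_i^*\sim t_{\nu_i}$. Let $q_{\max}$ be the $(1-\alpha)$-quantile of $M^*$ under $\Pr^*$. The event $\{M\le q_{\max}\}$ defines simultaneous confidence intervals.

This is the normal-theory version of the procedure of Ditzhaus and Smaga (2023). Simultaneous intervals of this kind have also been derived from generalized pivots (Xiong and Mu, 2009). They are asymptotically exact and reduce to the Behrens–Fisher interval for $L=1$. Nevertheless, Theorem 1 does not extend to them.

**Theorem 3.** *Let $k\ge3$ and $n_1=\dots=n_k\ge3$, and let the contrasts be all pairwise differences. For every $\alpha\in(0,1)$ there are $\tau_1,\dots,\tau_k>0$ such that*

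$$\Pr(M\le q_{\max})<1-\alpha.$$

### 4.2 Two valid procedures

The first procedure applies a Šidák adjustment, as Tamhane (1977) did for Banerjee's interval.

The second retains the dependence between the contrasts by extending (4). Put $\gamma_i=\tau_i^2/\sum_j\tau_j^2$, and define $\widehat\gamma_i$ accordingly. The joint law of $(M,\widehat{\boldsymbol\gamma})$ depends on the parameters only through $\boldsymbol\gamma$. For $\omega>0$, let $\kappa^\omega(\boldsymbol\gamma)$ be the $(1-\alpha)$-quantile of $M^2\exp\{\omega K_0(\boldsymbol\gamma,\widehat{\boldsymbol\gamma})\}$ under $\boldsymbol\gamma$, and set

$$\widehat q_\omega^{\,2}=\sup_{\boldsymbol\gamma'\in\mathcal S^\circ}\kappa^\omega(\boldsymbol\gamma')\exp\{-\omega K_0(\boldsymbol\gamma',\widehat{\boldsymbol\gamma})\},$$

where $\mathcal S^\circ$ is the relative interior of $\mathcal S$. This is a smooth relative of the maximization over a nuisance confidence set proposed by Berger and Boos (1994). Let $g(\boldsymbol\gamma)$ denote the equicoordinate normal quantile, that is, the $(1-\alpha)$-quantile of $M$ with each $\widehat\tau_i$ replaced by $\tau_i$.

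**Theorem 4.** *Consider the normal model with arbitrary contrasts.*

*(a) The $L$ intervals based on $q$, each at level $(1-\alpha)^{1/L}$, have simultaneous coverage at least $1-\alpha$. The same is true for $q_r$, $r\in[0,1)$.*

*(b) For every $\omega>0$, $\Pr(M\le\widehat q_\omega)\ge1-\alpha$.*

*(c) Suppose that $\nu\to\infty$, $\omega\to\infty$, $\omega/\nu\to0$ and $\boldsymbol\gamma\to\boldsymbol\gamma_0\in\mathcal S^\circ$. Then $\widehat q_\omega\to g(\boldsymbol\gamma_0)$ in probability, and $\Pr(M\le\widehat q_\omega)\to1-\alpha$.*

## 5 Summary and discussion

Studentizing and rescaling is valid in finite samples for a single contrast of normal means, which settles Robinson's conjecture. The comparison with an exact geometric-mean interval explains the excess coverage and shows how to reduce it. For the maximum over all pairwise contrasts the guarantee fails, but it can be restored without asymptotic loss.

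Theorem 3 determines the sign of the coverage error at certain widely separated variances. It does not bound the worst-case deficit. Our results rely on normality of the errors whose scales are unknown, and they make no finite-sample claim for the nonparametric pooled bootstrap. We have not determined whether the rescaled Wald-type test with several degrees of freedom, or its multivariate analogue with matrix square roots, is conservative. Inequality (3) does not cover these cases, because their error distributions involve more than one scale.

## Appendix A: Proofs

### A.1 Proof of Lemma 1

Let $\varphi_a$ be the $N(0,a^2)$ density. For $a,x>0$, put $F(a,x)=\Pr(|aZ+N|\le x)$, $f_a(x)=E\varphi_a(x-N)$ and

$$m(a,x)=-a^2\frac{f_a'(x)}{f_a(x)}=\frac{E\{(x-N)\varphi_a(x-N)\}}{E\varphi_a(x-N)}.$$

These functions are smooth. Symmetry and the heat equation $a\,\partial_af_a=a^2f_a''$ give

$$\partial_xF=2f_a(x),\qquad a\,\partial_aF=-2m(a,x)f_a(x). \tag{5}$$

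We claim that

$$0<m(a,x)\le x,\qquad m(a,x)\text{ is nondecreasing in }a. \tag{6}$$

For $N=0$ we have $m(a,x)=x$. Otherwise, let $p$ be the density of $N$. The upper bound in (6) follows from

$$E\{N\varphi_a(x-N)\}=E\big[N\{\varphi_a(x-N)-\varphi_a(x+N)\};N>0\big]\ge0 .$$

Next, substitute $v=x-N$ and combine the contributions of $v$ and $-v$. This shows that $m(a,x)$ is the expectation of

$$b(v)=v\,\frac{p(v-x)-p(v+x)}{p(v-x)+p(v+x)}$$

under the density on $(0,\infty)$ proportional to $\{p(v-x)+p(v+x)\}\varphi_a(v)$.

Since $p$ is symmetric and unimodal, $p(v+x)\le p(v-x)$ for $v>0$. By log-concavity, $p(v+x)/p(v-x)$ is nonincreasing on the interval where $p(v-x)>0$. Thus $b$ is nonnegative and nondecreasing there. It is not almost everywhere zero, because

$$\int_0^\infty\{p(v-x)-p(v+x)\}\,dv=\Pr(|N|\le x)>0 .$$

For $a'>a$, the ratio $\varphi_{a'}(v)/\varphi_a(v)$ increases in $v>0$, so the expectation of $b$ is nondecreasing in $a$. This proves (6). The first assertion of the lemma now follows from (5).

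Define $\Lambda(x)=\int_1^x m(\sigma,v)^{-1}\,dv$. As $0<m(\sigma,v)\le v$, this is an increasing $C^1$ bijection onto $\mathbb R$. Fix $\beta\in(0,1)$, and let $x(\delta)$ solve $F(\sigma e^\delta,x(\delta))=\beta$. By (5) and the implicit function theorem, $x'(\delta)=m(\sigma e^\delta,x(\delta))$. Therefore

$$\frac{d}{d\delta}\Lambda(x(\delta))=\frac{m(\sigma e^\delta,x(\delta))}{m(\sigma,x(\delta))}.$$

By (6), the ratio is at least one for $\delta>0$ and at most one for $\delta<0$. In both cases, integration gives $\Lambda(x(\delta))\ge\Lambda(x(0))+\delta$. This ordering of all quantiles is the asserted inequality. $\square$

### A.2 Proof of Theorem 1

Take $\Lambda$ from Lemma 1 for the true $\sigma$. Put $Y=\frac12\sum_i\lambda_i\log W_i$, and define $Y^*$ from $\mathbf W^*$ in the same way.

The variable $\Lambda(|\sigma Z+N|)$ has a positive density on $\mathbb R$ and is independent of $Y$. Hence there is a $c$ with

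$$\Pr\big(\Lambda(|\sigma Z+N|)-Y\le c\big)=1-\alpha .$$

Consequently, $d=\Lambda^{-1}(c+Y)$ satisfies $\Pr(|\widehat\theta-\theta|\le d)=1-\alpha$.

By (3), the normal part of (2) has standard deviation at least $\sigma e^{Y-Y^*}$, given the data and $\mathbf W^*$. Applying both assertions of Lemma 1 conditionally on $\mathbf W^*$ yields

$$\begin{aligned}\Pr{}^*(|D^*|\le d)&\le\Pr{}^*\big(|\sigma e^{Y-Y^*}Z^*+N^*|\le d\big)\\&\le\Pr{}^*\big(\Lambda(|\sigma Z^*+N^*|)+Y-Y^*\le c+Y\big)=1-\alpha .\end{aligned} \tag{7}$$

Thus $q(\mathbf s)\ge d$, which proves (a).

Equality in (3) requires $W_1^*/W_2^*=W_1/W_2$. Under the condition in (b), this has $\Pr^*$-probability zero. The first inequality in (7) is then strict, so $q(\mathbf s)>d$. Since $\widehat\theta-\theta$ has a positive density given $\mathbf W$, part (b) follows.

For (c), fix $\sigma_1$ and let $\sigma_2,\dots,\sigma_k\to0$. Then $q(\mathbf s)$ converges almost surely to $s_1$ times the $(1-\alpha)$-quantile of $|Z|/\sqrt{W_1}$. The coverage therefore tends to $1-\alpha$. $\square$

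### A.3 Proof of Theorem 2

The function $\kappa_r$ is continuous on $\mathcal S$. Indeed, the underlying laws are weakly continuous in $\boldsymbol\lambda$ and have continuous, strictly increasing distribution functions on $(0,\infty)$. So the maximum in (4) is attained.

**(a)** At the true weights, $\sigma^2W_i=s^2\widehat\lambda_i/\lambda_i$, and hence

$$\sigma^2G_r(\boldsymbol\lambda,\mathbf W)=s^2\exp\{-K_r(\boldsymbol\lambda,\widehat{\boldsymbol\lambda})\}.$$

The event $\{Z^2\le\kappa_r(\boldsymbol\lambda)G_r(\boldsymbol\lambda,\mathbf W)\}$ has probability $1-\alpha$. By the last display, it implies $|\widehat\theta-\theta|\le q_r(\mathbf s)$.

**(b)** Let $\boldsymbol\lambda$ be a maximizer in (4) for $r=0$. Then

$$\sum_i\frac{s_i^2}{W_i^*}\ \ge\ \prod_{i:\lambda_i>0}\Big(\frac{s_i^2}{\lambda_iW_i^*}\Big)^{\lambda_i}=\frac{q_0(\mathbf s)^2}{\kappa_0(\boldsymbol\lambda)G_0(\boldsymbol\lambda,\mathbf W^*)} .$$

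The inequality is almost surely strict. Either some $\lambda_i$ vanishes and a positive summand has been dropped, or equality would fix the value of $W_1^*/W_2^*$. It follows that $\Pr^*(|D^*|\le q_0(\mathbf s))<1-\alpha$, and so $q_0(\mathbf s)<q(\mathbf s)$.

**(c)** Put $y_i=\log W_i$. The cumulants of a log-gamma variable give

$$Ey_i=-\nu_i^{-1}+O(\nu_i^{-2}),\qquad Ey_i^2=2\nu_i^{-1}+O(\nu_i^{-2}),\qquad E|y_i|^3=O(\nu_i^{-3/2}).$$

For $r\in[-1,1]$, regard $\xi=-\log G_r(\boldsymbol\lambda,\mathbf W)$ as a function of $\mathbf y$. At $\mathbf y=\mathbf 0$ it vanishes, its gradient is $-\boldsymbol\lambda$, and its Hessian is $-r\{\operatorname{diag}(\boldsymbol\lambda)-\boldsymbol\lambda\boldsymbol\lambda^\top\}$. Its derivatives of orders one to three are bounded uniformly in $\mathbf y$, $r$ and $\boldsymbol\lambda$. Thus $E|\xi|^3=O(\nu^{-3/2})$ and

$$E\xi=\sum_i\frac{\lambda_i-r\lambda_i(1-\lambda_i)}{\nu_i}+O(\nu^{-3/2}),\qquad E\xi^2=2\sum_i\frac{\lambda_i^2}{\nu_i}+O(\nu^{-3/2}).$$

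Let $H$ be the distribution function of $\log Z^2$, and let $v_0=\log z^2$. The first three derivatives of $H$ are bounded, and $H''(v_0)/H'(v_0)=(1-z^2)/2$. For $a=O(\nu^{-1})$,

$$EH(v_0+a-\xi)=1-\alpha+H'(v_0)\Big\{a-E\xi-\frac{z^2-1}{4}E\xi^2\Big\}+O(\nu^{-3/2}).$$

The left side increases in $a$ and equals $1-\alpha$ at $a=\log\kappa_r(\boldsymbol\lambda)-v_0$. Hence, uniformly in $r$ and $\boldsymbol\lambda$,

$$\log\kappa_r(\boldsymbol\lambda)=\log z^2+\frac{z^2+1}{2}\sum_i\frac{\lambda_i^2}{\nu_i}+(1-r)\sum_i\frac{\lambda_i(1-\lambda_i)}{\nu_i}+O(\nu^{-3/2}). \tag{8}$$

Applying (8) with one group and $\widehat\nu\ge\nu$ degrees of freedom gives

$$\log(q_W^2/s^2)=\log z^2+\frac{z^2+1}{2}\sum_i\frac{\widehat\lambda_i^2}{\nu_i}+O(\nu^{-3/2}).$$

By (2), we have $q^2=s^2\kappa_{-1}(\widehat{\boldsymbol\lambda})$. The first expansion follows from (8) with $r=-1$.

For the second, we use Pinsker's inequality for Rényi divergences (van Erven and Harremoës, 2014):

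$$K_r(\boldsymbol\lambda,\widehat{\boldsymbol\lambda})\ge\tfrac12(1-r)\|\boldsymbol\lambda-\widehat{\boldsymbol\lambda}\|_1^2,\qquad r\in[0,1).$$

The explicit part of (8) is Lipschitz in $\boldsymbol\lambda$ with constant $C/\nu$. The maximum of $\log\kappa_r-K_r$ therefore exceeds its value at $\widehat{\boldsymbol\lambda}$ by at most

$$\sup_{x\ge0}\Big\{\frac{Cx}{\nu}-\frac{(1-r)x^2}{2}\Big\}+O(\nu^{-3/2})=O\Big(\frac1{(1-r)\nu^2}+\nu^{-3/2}\Big).$$

Together with (8) at $\widehat{\boldsymbol\lambda}$, this proves (c). $\square$

### A.4 Proof of Theorem 3

Let $\nu\ge2$ be the common number of degrees of freedom, $f$ the density of $T\sim t_\nu$, and $t_i=(\bar X_i-\mu_i)/\widehat\tau_i$. Put $J=k-1$.

*Reduction.* Take $\boldsymbol\tau=(\varepsilon,1,\delta,\delta^2,\dots,\delta^{k-2})$ and let $\delta\downarrow0$. For every pair $i<j$ other than $(1,2)$, the standardized absolute difference tends to $|t_i|$. The same holds for the resampled differences. Define

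$$B(\eta,u)=\big\{\mathbf t\in[-u,u]^J:\ |t_2-\eta t_1|\le u\sqrt{1+\eta^2}\big\}.$$

Let $u(\eta)$ be the value for which this set has $f^{\otimes J}$-measure $1-\alpha$, and write $B(\eta)=B(\eta,u(\eta))$.

The limiting statistics have continuous distribution functions that increase strictly on $(0,\infty)$. So the quantiles converge, and the coverage tends to

$$C(\varepsilon)=\Pr\big((t_1,\dots,t_J)\in B(\varepsilon\rho)\big),\qquad\rho=\sqrt{W_1/W_2}.$$

Since $C(0)=1-\alpha$, it suffices to show that the right derivative $C'(0)$ is negative.

*Perturbing the cube.* Put $u_0=u(0)$ and $Q=[-u_0,u_0]^J=B(0)$. Let $\bar E$ denote expectation over $T$ conditional on $|T|\le u_0$.

The last constraint in $B(\eta,u)$ removes two opposite wedges of height $\eta|t_1|+O(\eta^2)$ from the cube. Thus, for continuous $\phi$ that is even in each coordinate,

$$\int_{B(\eta,u)}\phi=\int_{[-u,u]^J}\phi-\eta\int_{[-u,u]^J\cap\{t_2=u\}}|t_1|\phi+o(\eta)$$

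as $\eta\downarrow0$, locally uniformly in $u>0$. Taking $\phi=f^{\otimes J}$ gives

$$u(\eta)=u_0+\eta\,\frac{\bar E|T|}{2J}+o(\eta).$$

Hence $\int_{B(\eta)}\phi-\int_Q\phi=\eta\,\mathcal D(\phi)+o(\eta)$, where

$$\mathcal D(\phi)=\frac{\bar E|T|}{J}\sum_{i=1}^J\int_{Q\cap\{t_i=u_0\}}\phi-\int_{Q\cap\{t_2=u_0\}}|t_1|\phi .$$

*Averaging over the scales.* Given $W_1,W_2$, the vector $(t_1,\dots,t_J)$ has density

$$\phi_W(\mathbf t)=\sqrt{W_1W_2}\;\varphi_1(t_1\sqrt{W_1})\,\varphi_1(t_2\sqrt{W_2})\prod_{i=3}^Jf(t_i).$$

The function $u(\cdot)$ is bounded, because the maximum statistic is at most $\|\mathbf t\|_2$. Combined with the expansion above, this shows that the symmetric difference of $B(\eta)$ and $Q$ has volume at most $C_1\eta$ for all $\eta>0$.

The conditional difference quotient is therefore bounded by a constant times $\rho\sqrt{W_1W_2}=W_1$. Dominated convergence gives $C'(0)=\mathcal D(E[\rho\phi_W])$.

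Put $y(t)=(1+t^2/\nu)^{-1/2}$. Then $f\propto y^{\nu+1}$ and $E(W_1^ae^{-t^2W_1/2})\propto y(t)^{\nu+2a}$. Consequently,

$$E[\rho\phi_W(\mathbf t)]\ \propto\ f^{\otimes J}(\mathbf t)\,\frac{y(t_1)}{y(t_2)} .$$

Write $c=y(u_0)\in(0,1)$ and $y=y(T)\in[c,1]$. Evaluating the face integrals shows that $C'(0)$ is a positive multiple of

$$\frac1J\Big\{\bar E\Big(y+\frac{c^2}{y}\Big)+(J-2)\,\bar E(y)\,\bar E\Big(\frac cy\Big)\Big\}-\frac{\bar E(|T|y)}{\bar E|T|}. \tag{9}$$

*The sign.* On $[c,1]$, we have $y+c^2/y\le1+c^2<1+c$ and $c/y\le1+c-y$. The latter gives

$$\bar E(y)\,\bar E(c/y)\le(1+c)^2/4<(1+c)/2 .$$

So the first term of (9) is smaller than $(1+c)/2$. For the second term, the substitution $t\,dt=-\nu y^{-3}dy$ yields

$$\frac{\bar E(|T|y)}{\bar E|T|}=\frac{\int_c^1y^{\nu-1}\,dy}{\int_c^1y^{\nu-2}\,dy}\ge\frac{1+c}{2},$$

because $y^{\nu-2}$ is nondecreasing. Thus $C'(0)<0$. Choosing first $\varepsilon>0$ and then $\delta>0$ small enough completes the proof. $\square$

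### A.5 Proof of Theorem 4

**(a)** We use two published inequalities. For a centered normal vector $(V_\ell)$ and constants $d_\ell\ge0$,

$$\Pr(|V_\ell|\le d_\ell\text{ for all }\ell)\ge\prod_\ell\Pr(|V_\ell|\le d_\ell)$$

(Šidák, 1967). For bounded, nonnegative, nondecreasing functions of independent variables, the expectation of the product is at least the product of the expectations (Esary et al., 1967).

Each half-width is nondecreasing in every $\widehat\tau_i$. For $q$, this follows from Lemma 1. For $q_r$, it follows because $s^2e^{-K_r}$ equals $(\sum_i\lambda_i^{1-r}s_i^{2r})^{1/r}$ when $r>0$ and $\prod_i(s_i^2/\lambda_i)^{\lambda_i}$ when $r=0$.

Apply the first inequality conditionally on $\widehat{\boldsymbol\tau}$, and the second to the conditional coverage probabilities. Theorems 1 and 2 bound each of the resulting $L$ factors from below by $(1-\alpha)^{1/L}$.

**(b)** At the true $\boldsymbol\gamma$, the event $M^2\le\kappa^\omega(\boldsymbol\gamma)\exp\{-\omega K_0(\boldsymbol\gamma,\widehat{\boldsymbol\gamma})\}$ has probability at least $1-\alpha$. It implies $M\le\widehat q_\omega$.

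**(c)** Under any true $\boldsymbol\gamma$, the Cauchy–Schwarz inequality gives $M^2\le\sum_it_i^2$. Hoeffding's lemma gives

$$0\le K_0(\boldsymbol\gamma,\widehat{\boldsymbol\gamma})=\log\sum_i\gamma_iW_i-\sum_i\gamma_i\log W_i\le\tfrac12\max_i(\log W_i)^2=O_P(\nu^{-1}).$$

Neither bound involves $\boldsymbol\gamma$. Since $\omega/\nu\to0$, the functions $\kappa^\omega$ are eventually bounded on $\mathcal S^\circ$ by a common constant. Slutsky's lemma also shows that $\kappa^\omega(\boldsymbol\gamma_n')\to g(\boldsymbol\gamma_0)^2$ for every sequence $\boldsymbol\gamma_n'\to\boldsymbol\gamma_0$.

Now $\widehat{\boldsymbol\gamma}\to\boldsymbol\gamma_0$ in probability. The choice $\boldsymbol\gamma'=\widehat{\boldsymbol\gamma}$ gives $\widehat q_\omega^{\,2}\ge g(\boldsymbol\gamma_0)^2+o_P(1)$.

By Pinsker's inequality, the points with $\|\boldsymbol\gamma'-\widehat{\boldsymbol\gamma}\|_1>\omega^{-1/4}$ contribute at most $O(e^{-\sqrt\omega/2})$ to the supremum. The remaining points converge to $\boldsymbol\gamma_0$ in probability, uniformly, and so contribute at most $g(\boldsymbol\gamma_0)^2+o_P(1)$. Hence $\widehat q_\omega\to g(\boldsymbol\gamma_0)$ in probability. The coverage statement follows from the convergence of $M$ to its normal counterpart. $\square$
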